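\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Holes in a sea of dimers without planarity]{Interactions between holes in
a sea of dimers: the phase diagram without planarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider holes in a sea of dimers on a weighted bipartite graph that is periodic
in $d$ directions and need not be planar. It is shown that their interaction is
decided by the shape of the free energy as a function of the external field. On
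a facet of the free energy the slope is an integer vector and the holes are
confined. If the facet is bounded, their correlation is controlled by an optimal
transport problem whose cost is the support function of the facet. On the
complement of the facets (the amoeba) the correlation, summed over a sphere,
never falls below a constant. In two dimensions the Hessian determinant of the
free energy is bounded below on the amoeba by a universal constant, which bounds
the area of the amoeba by that of the Newton polygon. These results extend the
phase diagram of Kenyon, Okounkov and Sheffield to dimer systems that have no
determinantal solution.
\end{abstract}
\maketitle

\section{Introduction}

The study of holes in dimer systems goes back to Fisher and
Stephenson~\cite{FS}, who asked how the number of dimer coverings of the square
lattice responds to the removal of two distant vertices. For tilings by unit
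rhombi, Ciucu~\cite{CiuPNAS} proposed that distant holes of any shape should
interact like electric charges in the plane. Cases of this law, and of its
analogues on other planar lattices, were established by
Ciucu~\cite{CiuScale,CiuPer}, Dub\'edat~\cite{Dub} and Gilmore~\cite{Gil}, among
others. Gilmore also found that the power law is fragile: if the hexagon that
surrounds the holes is not regular, their correlation grows or decays
exponentially. This points to a question that comes before Coulomb's law.
\emph{In which dimer systems is the interaction between holes of long range, and
what law holds when it is not?}

For periodic planar bipartite graphs the phases were classified by Kenyon,
Okounkov and Sheffield~\cite{KOS}. The free energy is a convex function of an
external field. It is strictly convex on the interior of the amoeba of a certain
polynomial, where the system is liquid. On each complementary component it is
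affine with integer slope, and the system is gaseous or frozen. This theory
rests on Kasteleyn determinants, and so on planarity.

Much less is known for other graphs. Renormalisation reaches small perturbations
of planar models~\cite{GRT,GMRT}. Taggi~\cite{Tag} used reflection positivity to
prove long-range order of monomers on $\Z^d$ for $d\ge3$, and Taggi and
Wu~\cite{TW} proved a Mermin--Wagner theorem in two dimensions; see
also~\cite{KTW} for more general weights. Chandgotia, Sheffield and
Wolfram~\cite{CSW} obtained a variational principle on $\Z^3$. None of these
gives a criterion that decides the range of the interaction on a general
periodic graph.

This article supplies such a criterion, in every dimension and with no smallness
or symmetry assumption. Holes are confined \emph{exactly} when the field lies in
a facet of the free energy (Theorem~\ref{thm:main}). Facets have integer slope
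(Theorem~\ref{thm:facet}), and on a bounded facet Monge's transport problem
takes the place of Coulomb's law (Theorem~\ref{thm:rate}). In two dimensions the
Monge--Amp\`ere equation of~\cite{KOS} survives as an inequality with a
universal constant (Theorem~\ref{thm:area}). One consequence is a power-law
lower bound on the correlation of two monomers for a large class of non-planar
lattices (Corollary~\ref{cor:sym}).

Two limitations should be stated. On the amoeba only lower bounds of power type
are obtained, and not Coulomb's law itself. On a facet the transport cost gives
an upper bound for all holes, but the matching lower bound is proved only for
unit holes whose optimal pairing is unique.

The proofs adapt several known ideas. Swapping paths between two matchings goes
back to Heilmann and Lieb~\cite{HL} (see also~\cite{vdB}), and the finite-size
criterion is modelled on Simon's inequality~\cite{Sim}. An auxiliary activity
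for vacancies plays the part of the magnetic field in~\cite{ABF}. The central
step joins a sum rule of Stillinger--Lovett type~\cite{SL} to an interior
estimate in the manner of Keller and Osserman~\cite{Kel,Oss}.

\section{Set-up and Results}

Let $G$ be a connected, locally finite bipartite graph on which $\Z^d$ acts
freely, preserving colours and with finitely many orbits of vertices. The
letters $b$ and $w$ always denote black and white vertices. Each edge $e$ has a
weight $a_e>0$, invariant under the action. Put $G_n=G/n\Z^d$. It is assumed
throughout that
\begin{equation}\label{eq:H}
\text{every edge of the multigraph $G_1$ lies in a perfect matching of $G_1$.}
\end{equation}
This holds, for instance, if $G$ is regular.

Fix a fundamental domain, call its translates \emph{cells}, and let
$[v]\in\Z^d$ be the index of the cell containing $v$. Fix a norm $|\cdot|$ on
$\R^d$ and put $\dist(u,v)=|[u]-[v]|$, minimised over lifts if $u,v\in G_n$. For
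an edge $e=bw$ of $G$ let $\delta_e=[b]-[w]$, and choose $\rho\ge1$ with
$|\delta_e|\le\rho$ for all $e$. In the \emph{field} $h\in\R^d$ the edge $e$ has
weight $a_e^h=a_e\exp(h\cdot\delta_e)$.

Holes are made by deleting a finite set $S$ of vertices. The set is
\emph{neutral} if it has as many black as white vertices, and its \emph{dipole
moment} is
\[
D(S)=\sum_{w\in S}[w]-\sum_{b\in S}[b].
\]
For $t\ge0$ let $Z_n^{h,t}(S)$ be the total weight of all matchings of
$G_n\setminus S$, where each edge $e$ contributes a factor $a_e^h$ and each
uncovered vertex (a \emph{vacancy}) a factor $t$. The \emph{correlation} of the
holes and the \emph{free energy} are
\[
\omega_n^{h,t}(S)=\frac{Z_n^{h,t}(S)}{Z_n^{h,t}(\emptyset)},\qquad
F_n(h,t)=\frac{1}{n^d}\log Z_n^{h,t}(\emptyset).
\]
The case of interest is $t=0$, where only dimer coverings are counted, and $t$
is then dropped from the notation. An edge $e=bw$ is occupied with probability
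$p_e=a_e^h\omega_n^{h,t}(b,w)$, and
\[
\nabla_h F_n=\sum_{e\in G_1}p_e\delta_e .
\]
For $t=0$ this \emph{slope} lies in the \emph{Newton polytope} $\mathcal N$, the
convex hull of the vectors $\sum_{e\in M}\delta_e$ over the perfect matchings
$M$ of $G_1$.

By Proposition~\ref{prop:bound} below, $F_n(h,t)$ has a limit $F(h,t)$, which is
convex in $h$. A \emph{facet} is a maximal connected open set on which
$F(h)=F(h,0)$ is affine. Facets are convex and have distinct slopes. The
complement $\mathcal A$ of their union is called the \emph{amoeba}. When $d=2$
and $G$ is periodically embedded in the plane, it is the amoeba of~\cite{KOS}.

Finally, let $\Sigma(b,r)$ be the set of $w$ with
$r-\rho<\dist(b,w)\le r+\rho$, and put
\[
\bar a=\max_w\sum_{e\ni w}a_e^h,\qquad
\Phi_n^h(r)=\bar a\,\max_b\sum_{w\in\Sigma(b,r)}\omega_n^h(b,w).
\]

\begin{thm}\label{thm:main}
For every $h\in\R^d$ the following are equivalent.
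\begin{enumerate}[\rm(i)]
\item The field $h$ lies in a facet.
\item $F(h,t)-F(h)=O(t^2)$ as $t\to0$.
\item There are $C,\alpha>0$ such that
$\omega_n^h(b,w)\le C\exp(-\alpha\dist(b,w))$ for all large $n$ and all
$b,w\in G_n$.
\item $\liminf_n\Phi_n^h(r)<1$ for some $r\ge0$.
\end{enumerate}
\end{thm}

Thus if $h\in\mathcal A$ then, for every $r\ge1$ and all large $n$, some two
unit holes at distance $r+O(1)$ have correlation at least $c\,r^{1-d}$. No
intermediate regime exists between this and exponential decay.

\begin{thm}\label{thm:facet}
Let $\mathcal D$ be a facet and let $h\in\mathcal D$.
\begin{enumerate}[\rm(a)]
\item The slope of $F$ on $\mathcal D$ lies in $\mathcal N\cap\Z^d$. In
particular there are finitely many facets.
\item For every neutral $S$ the limit $\omega^h(S)=\lim_n\omega_n^h(S)$ exists,
and
\[
\omega^h(S)=\exp\big((h-h')\cdot D(S)\big)\,\omega^{h'}(S)
\qquad(h'\in\mathcal D).
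\]
Hence the random dimer covering of $G_n$ converges locally to a measure that
depends only on $\mathcal D$.
\item There is $\alpha>0$ such that, for all neutral $S$ and $T$,
\[
\omega^h(S\cup(T+x))=\omega^h(S)\,\omega^h(T)+O(\exp(-\alpha|x|))
\qquad(x\to\infty).
\]
\end{enumerate}
\end{thm}

For general $h$, a \emph{limiting correlation} is a pointwise limit $\omega$ of
$\omega_n^h$ on neutral sets along a subsequence. These exist by
Proposition~\ref{prop:bound}. Along the same subsequence $\nabla F_n(h)$ tends
to a subgradient $s$ of $F$ at $h$. Define the \emph{contact set} and the
\emph{tension} by
\[
\mathcal K=\{h':F(h')=F(h)+s\cdot(h'-h)\},\qquad
\tau(x)=\sup_{h'\in\mathcal K}(h'-h)\cdot x .
\]
If $h$ lies in a facet then $\mathcal K$ is the closure of that facet.

\begin{thm}\label{thm:rate}
Let $\omega$ be a limiting correlation at $h$ whose contact set is bounded.
\begin{enumerate}[\rm(a)]
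\item As $\dist(b,w)\to\infty$,
\[
\omega(b,w)\ge\exp\big(-\tau([w]-[b])-o(\dist(b,w))\big).
\]
\item Suppose that $h$ lies in a facet. Then every neutral set
$S=\{b_i,w_i\}_{i\le k}$ satisfies
\[
\omega(S)\le C^k k!\,\exp\Big(-\min_{\sigma\in\mathfrak S_k}
\sum_i\tau([w_{\sigma(i)}]-[b_i])\Big).
\]
Suppose moreover that $[b_i]=Rx_i+o(R)$ and $[w_i]=Ry_i+o(R)$ as $R\to\infty$,
and that the identity is the only permutation minimising
$\sum_i\tau(y_{\sigma(i)}-x_i)$. Then
\[
\omega(S)\sim\prod_i\omega(b_i,w_i)
=\exp\Big(-R\sum_i\tau(y_i-x_i)+o(R)\Big).
\]
\end{enumerate}
\end{thm}

\begin{rmk}
Part (b) says that opposite charges are joined by strings, paired so as to
minimise the total tension. That a facet should be the Wulff shape of a line
tension is the familiar picture from the theory of crystal shapes~\cite{BEF}.
For planar graphs the bounded facets are the gaseous phases, so $\tau$ can be
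read off from the corresponding oval of the amoeba. Theorem~\ref{thm:facet}(a)
is the counterpart for permanents of a theorem of Forsberg, Passare and
Tsikh~\cite{FPT} on amoebae of polynomials.
\end{rmk}

\begin{thm}\label{thm:area}
Let $d=2$. Then
\[
\det\Hess F\ge\frac{1}{(36\pi)^2}\quad\text{almost everywhere on $\mathcal A$},
\]
and $\operatorname{area}(\mathcal A)\le(36\pi)^2\operatorname{area}(\mathcal N)$.
At every interior point $h$ of $\mathcal A$ the function $F$ is strictly convex,
and every limiting correlation satisfies $\log\omega(b,w)=o(\dist(b,w))$.
\end{thm}

\begin{rmk}
For planar graphs $\det\Hess F=\pi^{-2}$ on the interior of the
amoeba~\cite{KOS,PR}. In the electrostatic analogy $\Hess F$ is the permittivity
of the sea, and one expects two opposite unit holes to have the Coulomb exponent
$1/(2\pi\sqrt{\det\Hess F})$. The theorem shows that a long-range phase cannot
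have arbitrarily small permittivity, in the spirit of the universal jump of
Nelson and Kosterlitz~\cite{NK}. The constant $36\pi$ is not claimed to be
sharp.
\end{rmk}

Since facets have integer slope, symmetry alone can force a long-range phase, as
in the theorem of Lieb, Schultz and Mattis~\cite{LSM}.

\begin{cor}\label{cor:sym}
Let $V\subset\Z^d$ be a finite set of vectors with odd coordinate sum that
contains the unit vectors. For $v\in V$ join each $x\in\Z^d$ to $x+v$ by an edge
of weight $a_v>0$, and suppose that $V$ and the weights are invariant under
permutations and sign changes of the coordinates. Let the lattice of even
vectors act by translation. Then $h=0$ lies in the amoeba, and for every odd $x$
\[
\liminf_n\omega_n^0(0,x)\ge c\,|x|^{-2d(d-1)} .
\]
\end{cor}

An example is the square lattice with knight's moves of any weight.

In what follows $C$, $c$ and $\alpha$ are positive constants that may change
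from line to line. They do not depend on $n$ or $t$, and they are locally
uniform in $h$ on the set under discussion. Indices are omitted from $\omega$
when no confusion can arise.

\section{Exact Inequalities}

The superposition of two matchings $M$ and $M'$ is a disjoint union of paths and
cycles whose edges belong alternately to $M$ and $M'$. To \emph{swap} such a
path or cycle is to exchange its edges between $M$ and $M'$. Every inequality in
this section comes from an operation of this kind.

\begin{prop}\label{prop:per}
Let $t=0$ and $S=\{b_i,w_i\}_{i\le k}$, and write
$\Pi_\sigma=\prod_i\omega(b_i,w_{\sigma(i)})$. Then
\[
|\omega(S)-\Pi_{\mathrm{id}}|\le\sum_{\sigma\ne\mathrm{id}}\Pi_\sigma .
\]
\end{prop}

\begin{proof}
Superimpose perfect matchings of $G_n\setminus S$ and of $G_n$. The path that
starts at $b_k$ ends at some $w_j$, and swapping it gives
\[
\omega(S)\le\sum_j\omega(b_k,w_j)\,\omega(S\setminus\{b_k,w_j\}).
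\]
By induction $\omega(S)\le\sum_\sigma\Pi_\sigma$.

For the lower bound put $S_j=\{b_i,w_i\}_{i\le j}$, and superimpose perfect
matchings of $G_n\setminus S_{j-1}$ and of $G_n\setminus\{b_j,w_j\}$. The path
from $b_j$ ends at $w_j$ or at some $b_i$ with $i<j$. Swapping it gives
\[
\omega(S_{j-1})\,\omega(b_j,w_j)\le\omega(S_j)+
\sum_{i<j}\omega(S_j\setminus\{b_i,w_j\})\,\omega(b_i,w_j).
\]
Multiply by $\prod_{i>j}\omega(b_i,w_i)$. By the upper bound, the last sum is
then at most the sum of $\Pi_\sigma$ over those $\sigma$ whose largest non-fixed
point is $j$. Summing over $j$ completes the proof.
\end{proof}

The next result is a version, with vacancies, of an inequality used by Jerrum,
Sinclair and Vigoda~\cite{JSV}. In it $x$ or $y$ may be \emph{absent}, in which
case it is simply left out of the sets concerned.

\begin{prop}\label{prop:tri}
Let $t\ge0$ and let $e=b'w$ be an edge. If $x$ is black or absent, and $y$ is
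white or absent, then
\[
a_e^h\,\omega(x,w)\,\omega(b',y)\le16\,\omega(x,y).
\]
\end{prop}

\begin{proof}
Take matchings $M$ of $G_n\setminus\{x,w\}$ and $M'$ of $G_n\setminus\{b',y\}$.
The multigraph $U=M+M'+e$ has maximum degree at most two, and degree at most one
at $x$ and $y$. Colour the edges of $M$ with $1$ and those of $M'$ with $2$. Now
recolour the components that contain $e$, $x$ or $y$ alternately, in such a way
that colour $1$ avoids $x$ and $y$. This is possible because a path from $x$ to
$y$ has odd length.

The result is a matching of $G_n\setminus\{x,y\}$ and a matching of $G_n$, with
the same total number of vacancies as before. It determines $U$, and it
determines $(M,M')$ except on at most four components of $U-e$. So it has at
most $16$ preimages.
\end{proof}

Gilmore~\cite{Gil} considers whether holes can increase the number of tilings of
a hexagon. On a torus they can do so by a bounded factor at most. For
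vertex-transitive graphs, results of this kind are due to Kenyon, Randall and
Sinclair~\cite{KRS} and to Csikv\'ari~\cite{Csi}.

\begin{prop}\label{prop:bound}
There is $t_1\in(0,1)$, locally uniform in $h$, such that for $0\le t\le t_1$
and all vertices $v,b,w$ of $G_n$,
\[
\omega(v)\le C,\qquad\omega(b,w)\le C,\qquad 0\le F_n(h,t)-F_n(h)\le Ct .
\]
For $t=0$ and neutral $S$ of size $2k$ one has $\omega(S)\le C^kk!$. The limit
$F(h,t)=\lim_nF_n(h,t)$ exists for every $t\ge0$.
\end{prop}

\begin{proof}
The expected number of vacancies per cell is $t\,\partial_tF_n$. The function
$F_n$ is convex in $\log t$, and $F_n(h,1)-F_n(h,0)\le C$ because $G_n$ has a
perfect matching. So this number is at most $C/\log(1/t)$, which is at most
$1/2$ for $t\le t_1$.

Suppose $G_1$ has $N$ edges, and call $e$ \emph{likely} if $p_e\ge1/(4N)$. The
likely edges that meet a set $X$ of black vertices of $G_1$ have total
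probability at least $|X|-3/4$, so they reach at least $|X|$ white vertices. By
Hall's theorem the likely edges contain a perfect matching $M_0$. Direct every
edge from white to black, and give each likely edge the opposite direction as
well. By~\eqref{eq:H} every edge outside $M_0$ lies on an $M_0$-alternating
cycle, so $G_1$ becomes strongly connected. If $b\to w\to b'$ is a directed path
in $G_n$, then Proposition~\ref{prop:tri} gives
\begin{equation}\label{eq:step}
\omega(b',y)\le C\,\omega(b,y)\qquad\text{for $y$ white or absent.}
\end{equation}

Given any $b$ and $w$, choose a neighbour $b'$ of $w$. A directed path of
bounded length leads from $b'$ to a translate $b+x$ of $b$. By~\eqref{eq:step}
and Proposition~\ref{prop:tri},
\[
\omega(b,w)\,\omega(b+x,y)\le C\,\omega(b,y).
\]
Sum over all white $y$. The sums of $\omega(b+x,y)$ and of $\omega(b,y)$ are
equal and positive, so $\omega(b,w)\le C$. The bound on $\omega(S)$ now follows
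from Proposition~\ref{prop:per}.

For $t>0$, taking $y$ absent in~\eqref{eq:step} shows that the numbers
$\omega(b)$ are within a constant factor of each other. Black and white
vacancies are equinumerous, so some $w$ has $\omega(w)\ge\min_b\omega(b)$. For a
neighbour $b'$ of this $w$, Proposition~\ref{prop:tri} gives
$\omega(w)\omega(b')\le C$. Hence $\omega(v)\le C$ for black $v$, and then for
white $v$ too. Since $\partial_tF_n$ is the sum of $\omega(v)$ over a cell, the
bound on $F_n(h,t)-F_n(h)$ follows.

Finally, for $t>0$ deleting an edge $e$ changes $\log Z$ by at most
$\log(1+a_e^h/t^2)$. Cutting $G_n$ into cubes of large fixed side therefore
shows that $F_n(h,t)$ converges. The bound just proved extends this to $t=0$.
\end{proof}

The last two inequalities compare two different systems. The first bounds
correlations without vacancies by correlations with them.

\begin{prop}\label{prop:simon}
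Let $t\ge0$ and $\dist(b,w)>r+\rho$. Then
\[
\omega_n^h(b,w)\le\theta\max_{\dist(b,b')\le r+2\rho}\omega_n^h(b',w),
\]
where
\[
\theta=t\,\omega_n^{h,t}(b)\cdot\#\{b':\dist(b,b')\le r\}
+\bar a\sum_{w'\in\Sigma(b,r)}\omega_n^{h,t}(b,w').
\]
\end{prop}

\begin{proof}
Let $M$ be a perfect matching of $G_n\setminus\{b,w\}$ and let $M'$ be a
matching of $G_n$ with vacancies of weight $t$. The path from $b$ passes from
black to white along $M'$ and from white to black along $M$. Follow it until it
ends or first reaches a black vertex at distance more than $r$ from $b$. It
cannot meet $w$ before then.

Suppose it ends at a vertex $b'$ within distance $r$ of $b$. Then $b'$ is a
vacancy of $M'$. Swapping the path shows that such pairs contribute at most
$t\,\omega_n^{h,t}(b)\,\omega_n^h(b',w)$.

Otherwise the last edge followed is some $e=w'b'\in M$ with $w'\in\Sigma(b,r)$.
Delete $e$ and swap the path from $b$ to $w'$. Now $M$ has holes $b',w$ and $M'$
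has holes $b,w'$. For given $e$ this operation is injective, so such pairs
contribute at most $a_e^h\,\omega_n^{h,t}(b,w')\,\omega_n^h(b',w)$.
\end{proof}

If for each $b$ one has $\theta\le\theta_0<1$ for some $r\le r_0$, then
iteration and Proposition~\ref{prop:bound} give
\begin{equation}\label{eq:decay}
\omega_n^h(b,w)\le C\exp(-\alpha\dist(b,w))\qquad(b,w\in G_n),
\end{equation}
with constants that depend on $\theta_0$ and $r_0$ but not on $n$.

Write $\Lambda_r=\{v\in G:|[v]|\le r\}$.

\begin{prop}\label{prop:transfer}
Suppose that $\Lambda_{r+2\rho}$ is mapped injectively into $G_n$ and into
$G_{n'}$. Let $S\subset\Lambda_r$, $T\subset G_n$ and $T'\subset G_{n'}$ be
neutral, with $T$ and $T'$ disjoint from $\Lambda_{r+2\rho}$. Write
$\omega=\omega_n^h$, $\omega'=\omega_{n'}^{h'}$ and $g=h-h'$. Then
\[
\omega(S\cup T)\,\omega'(T')\le
\exp(g\cdot D(S))\,\omega(T)\,\omega'(S\cup T')+\mathcal E,
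\]
where
\[
\mathcal E=\sum a_e^h\exp(g\cdot D(b,w'))\;
\omega\big((S\setminus\{b\})\cup\{b'\}\cup T\big)\;\omega'(T'\cup\{b,w'\}).
\]
The sum is over black $b\in S$ and edges $e=w'b'$ with
$w'\in\Lambda_{r+\rho}\setminus S$ and $b'\notin\Lambda_r$.
\end{prop}

\begin{proof}
Let $M$ and $M'$ be perfect matchings of $G_n\setminus(S\cup T)$ and
$G_{n'}\setminus T'$. They can be superimposed inside $\Lambda_{r+2\rho}$.
Consider an alternating path from $b$ to $w'$ that begins and ends with edges of
$M'$. The sum of $\delta_e$ over its edges in $M'$, less the sum over its edges
in $M$, is $-D(b,w')$. So the weight of the pair before the path is swapped is
$\exp(g\cdot D(b,w'))$ times the weight afterwards.

Follow the paths from the black vertices of $S$. If none reaches a black vertex
outside $\Lambda_r$, then they end at the white vertices of $S$, and swapping
all of them gives the first term. Otherwise take a path that does so, cut it at
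the first such vertex, and swap as in the previous proof. These \emph{escaping}
pairs contribute at most $\mathcal E$.
\end{proof}

Take $T=T'=\emptyset$, fix $S$, and let $r$ be a small multiple of $\min(n,n')$.
If $\omega'$ satisfies~\eqref{eq:decay} and $g$ is small enough, then
Proposition~\ref{prop:bound} gives $\mathcal E\le C_S\exp(-\alpha r)$. Hence
\begin{equation}\label{eq:compare}
\omega_n^h(S)\le\exp((h-h')\cdot D(S))\,\omega_{n'}^{h'}(S)
+C_S\exp(-\alpha\min(n,n')).
\end{equation}
No decay of $\omega_n^h$ has been assumed here.

\section{A Sum Rule}

In this section $0<t\le t_1$, and $M$ and $M'$ are independent random matchings
of $G_n$ with parameters $h$ and $t$. Let $m=t\,\partial_tF_n$ be the expected
number of vacancies per cell, and put
\[
\chi_n(h,t)=\frac{m}{t^2}=\frac1t\sum_{v\in\text{cell}}\omega(v).
\]

For a component $\gamma$ of the superposition, let $\delta(\gamma)\in\Z^d$ be
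the displacement along a lift of $\gamma$, which is defined up to sign. Then
\[
\sum_{e\in M}\delta_e-\sum_{e\in M'}\delta_e=\sum_\gamma\pm\delta(\gamma).
\]
Swapping preserves weights, so given the superposition the signs are independent
and uniform. The Hessian of $\log Z$ in $h$ is the covariance matrix of
$\sum_{e\in M}\delta_e$. This gives the sum rule
\begin{equation}\label{eq:sum}
\Hess F_n(h,t)=\frac{1}{2n^d}\,\E\sum_\gamma\delta(\gamma)\delta(\gamma)^{\!\top}.
\end{equation}

A vacancy $x$ of $M$ is an end of a path of the superposition, possibly of
length zero. Let $J(x,y)$ be the probability that $x$ is a vacancy of $M$ and
that the other end of its path is $y$. Clearly
\begin{equation}\label{eq:J1}
\sum_yJ(x,y)=t\,\omega(x).
\end{equation}
The other end is a vacancy of $M'$ if it has the colour of $x$, and of $M$
otherwise. Therefore
\begin{equation}\label{eq:J2}
J(x,y)\le\begin{cases}t^2\omega(x)\,\omega(y)&\text{for equal colours,}\\
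t^2\omega(x,y)&\text{for opposite colours.}\end{cases}
\end{equation}
If $b$ and $w$ are vacancies of $M$ on different paths, then swapping the path
at $w$ makes $w$ a vacancy of $M'$. Hence
\begin{equation}\label{eq:J3}
t^2\omega(b,w)\le J(b,w)+t^2\omega(b)\,\omega(w).
\end{equation}

The first consequence is that a large $\chi_n$ forces long paths, and so forces
the free energy to be curved. Here $\Delta$ is the Laplacian in $h$.

\begin{prop}\label{prop:curv}
With $\kappa=1+2/d$ one has
\[
\chi_n(h,t)^\kappa\le C\big(1+t^{-2}\Delta F_n(h,t)\big).
\]
\end{prop}

\begin{proof}
By~\eqref{eq:J2} and Proposition~\ref{prop:bound}, $J(x,y)\le Ct^2$. Let
$\ell\ge1$. By~\eqref{eq:J1}, the expected number per cell of vacancies of $M$
whose path ends at distance more than $\ell$ is at least
$t^2(\chi_n-C_0\ell^d)$, for some constant $C_0$. Each path has at most two
ends, so~\eqref{eq:sum} gives
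\[
\Delta F_n\ge c\,\ell^2t^2(\chi_n-C_0\ell^d).
\]
If $\chi_n\ge2C_0$, take $\ell^d=\chi_n/(2C_0)$. Otherwise the claim follows
from $\Delta F_n\ge0$.
\end{proof}

The second is that a moderate value of $\chi_n$, at a single value of $t$,
already confines the holes.

\begin{prop}\label{prop:crit}
There is $c_0>0$ with the following property. If $K\ge1$, $K^{d+1}t^2\le c_0$
and $\chi_n(h,t)\le K$, then~\eqref{eq:decay} holds, with constants that depend
on $K$ but not on $n$.
\end{prop}

\begin{proof}
Note that $\omega(v)\le tK$ for all $v$. Fix $b$ and put
$k=\lceil4\bar aK\rceil$. The shells $\Sigma(b,2\rho j)$ with $1\le j\le k$ are
disjoint. By~\eqref{eq:J1}, on one of them the sum of $J(b,w)$ is at most
$t^2K/k$. This shell has at most $Ck^{d-1}$ vertices. By~\eqref{eq:J3}, the
corresponding number $\theta$ in Proposition~\ref{prop:simon} satisfies
\[
\theta\le Ck^dt^2K+\bar aK/k+Ck^{d-1}t^2K^2\le\tfrac14+CK^{d+1}t^2 .
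\]
This is at most $1/2$ if $c_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i)$\Rightarrow$(ii). Suppose $F$ is affine on a ball centred at $h_0$. On this
ball the function $u(h,t)=F(h,t)-F(h)$ is convex in $h$, and $0\le u\le Ct$. Let
$\zeta$ be a non-zero smooth function supported in the ball and symmetric about
$h_0$, with $0\le\zeta\le1$. Define
\[
z(t)=1+t^{-2}\int u(h,t)\,\zeta(h)^d\,dh .
\]

Multiply the inequality of Proposition~\ref{prop:curv} by $\zeta^{d+2}$,
integrate by parts, and let $n\to\infty$. The affine function $F(h)$ is
orthogonal to $\Delta(\zeta^{d+2})$, and $|\Delta(\zeta^{d+2})|\le C\zeta^d$.
Therefore
\[
\limsup_n\int\chi_n(h,t)^\kappa\zeta^{d+2}\,dh\le Cz(t).
\]
Since $\zeta^{d+2}=(\zeta^d)^\kappa$, H\"older's inequality gives
$\limsup_n\int\chi_n\zeta^d\,dh\le Cz(t)^{1/\kappa}$. Now
$F_n(h,t)-F_n(h)=\int_0^t t'\chi_n(h,t')\,dt'$, and the integrand is bounded by
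Proposition~\ref{prop:bound}. By Fatou's lemma,
\[
z(t)\le1+Ct^{-2}\int_0^t t'\,z(t')^{1/\kappa}\,dt'.
\]

It follows that if $z(t)\le At^{-\beta}$ on $(0,t_1]$, with $A\ge1$ and
$0\le\beta\le1$, then $z(t)\le C_1A^{1/\kappa}t^{-\beta/\kappa}$ there. The
constant $C_1\ge1$ does not depend on $A$ or $\beta$. The hypothesis holds for
$\beta=1$ and some $A$, and iteration gives $z\le C_1^{\kappa/(\kappa-1)}$.
Finally, convexity of $u$ and symmetry of $\zeta$ give
\[
u(h_0,t)\le C\int u(h,t)\,\zeta^d\,dh\le Ct^2 .
\]
The constant is locally uniform for $h_0$ in the facet.

(ii)$\Rightarrow$(iii). Convexity in $\log t$ gives
\[
t^2\chi_n(h,t)\log2\le F_n(h,2t)-F_n(h,t).
\]
So there is $K\ge1$ such that $\limsup_n\chi_n(h,t)<K$ for every small $t$.
Choose $t$ with $K^{d+1}t^2\le c_0$ and apply Proposition~\ref{prop:crit}.

(iii)$\Rightarrow$(iv) is immediate.

(iv)$\Rightarrow$(i). By Proposition~\ref{prop:simon} with $t=0$, the
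bound~\eqref{eq:decay} holds along a subsequence $n'$. Let $h_1$ be close to
$h$, and apply~\eqref{eq:compare} to the two ends of an edge $e$. The
exponential factors cancel against those in the weights, so the edge
probabilities satisfy
\[
p_e(n,h_1)\le p_e(n',h)+C\exp(-\alpha\min(n,n')).
\]
On each side the probabilities of the edges at a vertex add up to $1$. Hence the
same bound holds for $|p_e(n,h_1)-p_e(n',h)|$. Taking $h_1=h$ shows that
$p_e(n',h)$ converges. Letting $n'\to\infty$ then gives a vector $s$ with
\begin{equation}\label{eq:slope}
|\nabla F_n(h_1)-s|\le C\exp(-\alpha n)\qquad\text{for all $h_1$ near $h$.}
\end{equation}
Thus $F$ is affine near $h$.
\end{proof}

If~\eqref{eq:decay} holds along any subsequence then (iv) holds. So
Proposition~\ref{prop:crit} yields, for all small $t$,
\begin{equation}\label{eq:gap}
\liminf_n\chi_n(h,t)\ge c\,t^{-2/(d+1)}\qquad(h\in\mathcal A).
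\end{equation}
In two dimensions this exponent can be converted into curvature.

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Call a path \emph{even} if its ends have the same colour, and \emph{odd}
otherwise. Define $f=f_n(h,t)\in[0,1]$ by letting $fm$ be the expected number
per cell of vacancies of $M$ on even paths.

Only odd paths contribute to the difference between the numbers of vacancies of
$M$ and $M'$, and each contributes $\pm2$. As in~\eqref{eq:sum}, the variance of
the number of vacancies is therefore twice the expected number of odd paths. An
odd path carries two vacancies of $M$ or none, with equal probability, so the
expected number of odd paths per cell is $(1-f)m$. Since the variance per cell
is $t\,\partial_tm$, one finds
\[
t\,\partial_tm=2(1-f)m,\qquad\text{that is,}\qquad t\,\partial_t\log\chi_n=-2f .
\]
Let $\langle\cdot\rangle_t$ denote the average over $t'\in[t,t_1]$ with respect
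to $dt'/t'$. Since $\chi_n(h,t_1)\le C$, the bound~\eqref{eq:gap} gives
\begin{equation}\label{eq:third}
\liminf_{t\to0}\,\liminf_n\,\langle f_n(h,\cdot)\rangle_t\ge\tfrac13
\qquad(h\in\mathcal A).
\end{equation}

An even path has exactly one vacancy of $M$. For $x\in\Z^2$ let $\nu(x)$ be the
expected number per cell of even paths with displacement $x$, measured from that
vacancy. Then $\sum_x\nu(x)=fm$. Each colour has $m/2$ vacancies per cell on
average, so~\eqref{eq:J2} gives $\nu(x)\le m^2/2$.

Fix a positive definite symmetric matrix $Q$ with $\det Q=1$. Spread the mass
$\nu(x)$ evenly over the unit square centred at $x$. This increases the integral
of $x\cdot Qx$ by $fm\tr Q/12$. Among densities of mass $fm$ that are bounded by
$m^2/2$, the integral of $x\cdot Qx$ is least for the one that fills an ellipse
$\{x\cdot Qx\le\text{const}\}$ of area $2f/m$. Its value is then $f^2/\pi$. Put
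$L_Q=\frac12\sum Q_{ij}\partial_i\partial_j$. Since $m\le Ct$, the sum
rule~\eqref{eq:sum} gives
\[
L_QF_n(h,t)\ge\frac{f_n(h,t)^2}{4\pi}-C_Q\,t .
\]

Integrate this against a smooth function $\phi\ge0$ of compact support, and use
$|F_n(h,t)-F_n(h)|\le Ct$. After averaging and applying Jensen's inequality, one
obtains
\[
\int F_n(h)\,L_Q\phi\,dh\ge\frac1{4\pi}\int\langle f_n(h,\cdot)\rangle_t^2\,
\phi\,dh-\frac{C_{Q,\phi}}{\log(t_1/t)} .
\]
Let $n\to\infty$ and then $t\to0$. By~\eqref{eq:third} and Fatou's lemma,
$L_QF\ge(36\pi)^{-1}\mathbf 1_{\mathcal A}$ in the sense of measures.

The pointwise Hessian of a convex function exists almost everywhere, and it is
the density of the absolutely continuous part of the distributional Hessian.
Also $\inf_Q\frac12\tr(QH)=\sqrt{\det H}$ for positive semidefinite $H$. Letting
$Q$ range over a countable dense set therefore gives
$\det\Hess F\ge(36\pi)^{-2}$ almost everywhere on $\mathcal A$.

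The Monge--Amp\`ere measure $X\mapsto\operatorname{area}(\partial F(X))$
dominates $\det\Hess F\,dh$, and its total mass is at most the area of
$\mathcal N$. This proves the bound on the area of $\mathcal A$.

A theorem of Aleksandrov (see~\cite[Chapter~2]{Fig}) states that a convex
function on a disc in $\R^2$ is strictly convex if its Monge--Amp\`ere measure
dominates a positive multiple of Lebesgue measure. So at an interior point $h$
of $\mathcal A$ every contact set is $\{h\}$, and $\tau=0$. The last assertion
follows from Proposition~\ref{prop:bound} and Theorem~\ref{thm:rate}(a), whose
proof below is independent of the present one.
\end{proof}

\section{Asymptotics}

From now on $t=0$.

\begin{proof}[Proof of Theorem~\ref{thm:facet}]
By the proof of Theorem~\ref{thm:main}, the bound~\eqref{eq:decay} holds for all
large $n$, with constants that are locally uniform in $\mathcal D$. For nearby
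$h,h'\in\mathcal D$ one may therefore use~\eqref{eq:compare} in both directions.
Taking $h=h'$ shows that $\omega_n^h(S)$ converges. The identity in (b) follows
for nearby fields, and then throughout $\mathcal D$ by connectedness. The
probability that given disjoint edges are occupied is
$\omega^h(S)\prod_e a_e^h$, where $S$ is the set of their ends. By the identity
this does not depend on $h\in\mathcal D$.

For (c), use Proposition~\ref{prop:transfer} with $n=n'$, $h=h'$ and $r=|x|/2$,
placing the distant set $T+x$ first in one system and then in the other. In the
first case each term of $\mathcal E$ has the exponentially small factor
$\omega(b,w')$. In the second it has the factor
$\omega((S\setminus\{b\})\cup\{b'\})$, which is exponentially small by
Proposition~\ref{prop:per}. The other factors are bounded, and the number of
terms is polynomial in $r$. Now let $n\to\infty$.

For (a), let $M$ and $M'$ be independent dimer coverings of $G_n$, and put
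$X(M)=n^{-1}\sum_{e\in M}\delta_e$. Every cell has as many black as white
vertices, so $X(M)\in\Z^d$. If $X(M)\ne X(M')$, then some edge of $M$ lies on a
cycle $\gamma$ with $\delta(\gamma)\ne0$. Translate this edge to the origin and
delete it from $M$. The result is an escaping pair as in the proof of
Proposition~\ref{prop:transfer}, with $r$ proportional to $n$. Summing over the
edges gives
\[
\Prob(X(M)\ne X(M'))\le C\exp(-\alpha n).
\]
Since $X=O(n^{d-1})$, its variance tends to zero, and so does the distance from
$\E X$ to $\Z^d$.

By~\eqref{eq:slope}, $\E X=n^{d-1}\nabla F_n(h)=n^{d-1}s+o(1)$. Hence
$n^{d-1}s\to0$ modulo $\Z^d$. Taking the $(d-1)$th finite difference in $n$
shows that $(d-1)!\,s\in\Z^d$. Restricting to $n\equiv1$ modulo $(d-1)!$ then
gives $s\in\Z^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Propositions~\ref{prop:per} and~\ref{prop:tri} pass to the limit $\omega$. Let
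$\Prob$ be the corresponding local limit of the random dimer coverings, and
$p_e$ its edge probabilities.

\emph{Step 1: all $\omega(b,w)$ are positive.} Direct every edge from white to
black, and give the edges with $p_e>0$ the opposite direction as well. As in
Proposition~\ref{prop:bound}, this makes $G_1$ strongly connected.

Suppose that some $v\ne0$ satisfies $v\cdot\delta(\gamma)\le0$ for every
directed cycle $\gamma$ of $G_1$, the displacement being taken along the
direction of the cycle. For any fractional perfect matching $p'$ of $G_1$, the
difference $p'-p$ is a non-negative combination of directed cycles. Hence
$v\cdot\nabla F_n\le v\cdot s$ everywhere. Then $\mathcal K$ contains the ray
from $h$ in the direction $v$, contrary to assumption.

So the displacements of the closed directed walks through a fixed vertex of
$G_1$ form a subsemigroup of $\Z^d$ that lies in no half-space
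$\{v\cdot x\le0\}$. Such a semigroup is a group. Every directed edge of $G_1$
thus lies on a closed walk of displacement zero, and every directed edge of $G$
lies on a directed cycle. As $G$ is connected, it is strongly connected.
Applying Proposition~\ref{prop:tri} along a directed path from $b$ to $w$ gives
$\omega(b,w)>0$.

\emph{Step 2: the rate exists.} Fix an edge $e=b_0w_0$. By
Proposition~\ref{prop:tri} the function
\[
\psi(x)=\log(16/a_e^h)-\log\omega(b_0,w_0+x)
\]
is subadditive on $\Z^d$. Hence $\lambda(x)=\lim_k\psi(kx)/k$ extends to a
convex, positively homogeneous function on $\R^d$, with
$\lambda\le\psi\le\lambda+o(|x|)$. By Step~1, Proposition~\ref{prop:tri} and
periodicity,
\[
-\log\omega(b,w)=\psi([w]-[b])+O(1)\qquad\text{for all $b$ and $w$.}
\]

\emph{Step 3: $\lambda\le\tau$.} The function $\lambda$ is the supremum of the
linear functions below it. So it suffices to take $g$ with
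$g\cdot x\le\lambda(x)$ for all $x$, and to show that $h'=h+g$ lies in
$\mathcal K$. By Step~2 and Proposition~\ref{prop:per}, every neutral $S$ of
size $2k$ satisfies
\begin{equation}\label{eq:tilt}
\exp(g\cdot D(S))\,\omega(S)\le C^kk!\,.
\end{equation}

For a finite set $A$ of vertices of $G$, let $W^h(A)$ be the total weight of the
perfect matchings of $A$. Then $W^{h'}(A)=\exp(-g\cdot D(A))\,W^h(A)$. Let $U$
be a cube of $L^d$ cells. For a dimer covering $M$ of $G$, let $A(M)$ be the set
covered by those edges of $M$ that lie inside $U$. This set contains a fixed
cube $U'$ of side $L'=L-O(1)$, so it takes at most $\exp(O(L^{d-1}))$ values.

The variable $-g\cdot D(A(M))$ is $O(L^d)$ and has mean
$L^dg\cdot s+O(L^{d-1})$. With probability at least $c/L$ it exceeds its mean by
at most $L^{d-1}$. Hence there is a set $A$ with
\[
\Prob(A(M)=A)\ge\exp(-o(L^d)),\qquad -g\cdot D(A)\le L^dg\cdot s+o(L^d).
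\]
A perfect matching of $A$ is a matching of $G_L$ with $O(L^{d-1})$ vacancies.
Proposition~\ref{prop:bound} with $t=1/L$ gives
$\log W^h(A)\le L^dF(h)+o(L^d)$, and therefore
\[
\log W^{h'}(A)\le L^d\big(F(h)+g\cdot s\big)+o(L^d).
\]

On the other hand, sort the dimer coverings of $G_{L'}$ by the edges that wrap
around the torus. There are $\exp(O(L^{d-1}))$ classes, and the heaviest class
in the field $h'$ gives a set $A'\subset U'$ with
\[
|U\setminus A'|=O(L^{d-1}),\qquad\log W^{h'}(A')\ge L^dF(h')-o(L^d).
\]

The set $S=A\setminus A'$ is neutral and has size $O(L^{d-1})$. Replacing the
perfect matching of $A$ by one of $A'$ shows, on each large torus and hence in
the limit, that $\omega(S)\ge\Prob(A(M)=A)\,W^h(A')/W^h(A)$. Equivalently,
\[
\exp(g\cdot D(S))\,\omega(S)\ge\Prob(A(M)=A)\,\frac{W^{h'}(A')}{W^{h'}(A)} .
\]
By~\eqref{eq:tilt} the left hand side is at most $\exp(o(L^d))$. Letting
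$L\to\infty$ gives $F(h')\le F(h)+g\cdot s$. Since $s$ is a subgradient at $h$,
equality holds and $h'\in\mathcal K$. This proves (a).

\emph{Step 4: facets.} Let $h$ lie in a bounded facet $\mathcal D$. By
Theorem~\ref{thm:facet}(b) and Proposition~\ref{prop:bound},
\[
\omega(b,w)\le C\exp\big(-(h'-h)\cdot([w]-[b])\big)\qquad(h'\in\mathcal D),
\]
where $C$ is uniform on the compact set $\mathcal K$. Optimising over $h'$ gives
$\omega(b,w)\le C\exp(-\tau([w]-[b]))$, and the first claim in (b) follows from
Proposition~\ref{prop:per}. For the second, this bound and (a) give
\[
\log\Pi_\sigma=-R\sum_i\tau(y_{\sigma(i)}-x_i)+o(R)
\]
for every $\sigma$. So $\Pi_\sigma/\Pi_{\mathrm{id}}\to0$ for
$\sigma\ne\mathrm{id}$, and Proposition~\ref{prop:per} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
Let $\mathcal L$ be the lattice of even vectors, let $e_1,\dots,e_d$ be the unit
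vectors, and use the maximum norm. The graph $G_1$ has two vertices,
so~\eqref{eq:H} holds. Take $\{0,e_1\}$ as the fundamental domain, with $0$
black. The edge from $0$ to $v$ has $\delta=e_1-v$. By symmetry the slope at
$h=0$ is
\[
\sum_vp_v(e_1-v)=e_1\notin\mathcal L .
\]
By Theorem~\ref{thm:facet}(a), $0\in\mathcal A$.

For odd $y$ write $\Omega(y)=\omega_n^0(0,y)$. Some $v\in V$ has
$p_v=p_{-v}\ge1/|V|$, so Proposition~\ref{prop:tri} gives
$\Omega(y\pm v-v')\ge c\,\Omega(y)$ for all $v'\in V$. The vectors $\pm v-v'$
generate $\mathcal L$ as a semigroup. Hence a bounded change of $y$ changes
$\Omega(y)$ by a bounded factor, and $\Omega(y)\ge c$ for bounded $y$.
Proposition~\ref{prop:tri} also gives
\begin{equation}\label{eq:super}
\Omega(y+y'+e_1)\ge c\,\Omega(y)\,\Omega(y').
\end{equation}

Fix $r\ge1$. By Theorem~\ref{thm:main}, for all large $n$ there is $y$ with
$|y|=r+O(1)$ and $\Omega(y)\ge c\,r^{1-d}$. By symmetry one may assume that its
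first coordinate is $r+O(1)$. Apply~\eqref{eq:super} with $y'$ obtained from $y$
by changing the signs of all the other coordinates. This shows that
$\Omega\ge c\,r^{2-2d}$ within bounded distance of $2re_1$, and hence, by
symmetry, of each $\pm2re_i$. Combining $d$ such vectors by
means of~\eqref{eq:super} gives
\[
\liminf_n\Omega(x)\ge c\prod_i(1+|x_i|)^{2-2d}\ge c\,|x|^{-2d(d-1)} .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABF}M.~Aizenman, D.~J.~Barsky, and R.~Fern\'andez. \emph{The phase
transition in a general class of Ising-type models is sharp,} J. Stat. Phys.
Vol. 47 (1987), pp. 343--374.

\bibitem{vdB}J.~van den Berg. \emph{On the absence of phase transition in the
monomer-dimer model,} Perplexing Problems in Probability, Birkh\"auser (1999),
pp. 185--195.

\bibitem{BEF}J.~Bricmont, A.~El Mellouki, and J.~Fr\"ohlich. \emph{Random
surfaces in statistical mechanics: roughening, rounding, wetting,\dots,} J.
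Stat. Phys. Vol. 42 (1986), pp. 743--798.

\bibitem{CSW}N.~Chandgotia, S.~Sheffield, and C.~Wolfram. \emph{Large deviations
for the 3D dimer model,} arXiv:2304.08468.

\bibitem{CiuPNAS}M.~Ciucu. \emph{Dimer packings with gaps and electrostatics,}
Proc. Natl. Acad. Sci. USA Vol. 105 (2008), pp. 2766--2772.

\bibitem{CiuScale}M.~Ciucu. \emph{The scaling limit of the correlation of holes
on the triangular lattice with periodic boundary conditions,} Mem. Amer. Math.
Soc. Vol. 199 (2009), no. 935.

\bibitem{CiuPer}M.~Ciucu. \emph{Gaps in dimer systems on doubly periodic planar
bipartite graphs,} Proc. Amer. Math. Soc. Vol. 145 (2017), pp. 4931--4944.

\bibitem{Csi}P.~Csikv\'ari. \emph{Matchings in vertex-transitive bipartite
graphs,} Israel J. Math. Vol. 215 (2016), pp. 99--134.

\bibitem{Dub}J.~Dub\'edat. \emph{Dimers and families of Cauchy--Riemann
operators I,} J. Amer. Math. Soc. Vol. 28 (2015), pp. 1063--1167.

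\bibitem{Fig}A.~Figalli. \emph{The Monge--Amp\`ere Equation and Its
Applications,} European Mathematical Society (2017).

\bibitem{FS}M.~E.~Fisher and J.~Stephenson. \emph{Statistical mechanics of
dimers on a plane lattice. II,} Phys. Rev. Vol. 132 (1963), pp. 1411--1431.

\bibitem{FPT}M.~Forsberg, M.~Passare, and A.~Tsikh. \emph{Laurent determinants
and arrangements of hyperplane amoebas,} Adv. Math. Vol. 151 (2000), pp. 45--70.

\bibitem{Gil}T.~Gilmore. \emph{Interactions between interleaving holes in a sea
of unit rhombi,} arXiv:1601.01965.

\bibitem{GMRT}A.~Giuliani, V.~Mastropietro, B.~Renzi, and F.~Toninelli.
\emph{Rough-to-frozen transition in non-integrable dimer models,}
arXiv:2611.05516.

\bibitem{GRT}A.~Giuliani, B.~Renzi, and F.~Toninelli. \emph{Weakly nonplanar
dimers,} Probab. Math. Phys. Vol. 4 (2023), pp. 891--934.

\bibitem{HL}O.~J.~Heilmann and E.~H.~Lieb. \emph{Theory of monomer-dimer
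systems,} Comm. Math. Phys. Vol. 25 (1972), pp. 190--232.

\bibitem{JSV}M.~Jerrum, A.~Sinclair, and E.~Vigoda. \emph{A polynomial-time
approximation algorithm for the permanent of a matrix with nonnegative entries,}
J. ACM Vol. 51 (2004), pp. 671--697.

\bibitem{Kel}J.~B.~Keller. \emph{On solutions of $\Delta u=f(u)$,} Comm. Pure
Appl. Math. Vol. 10 (1957), pp. 503--510.

\bibitem{KRS}C.~Kenyon, D.~Randall, and A.~Sinclair. \emph{Approximating the
number of monomer-dimer coverings of a lattice,} J. Stat. Phys. Vol. 83 (1996),
pp. 637--659.

\bibitem{KOS}R.~Kenyon, A.~Okounkov, and S.~Sheffield. \emph{Dimers and
amoebae,} Ann. of Math. Vol. 163 (2006), pp. 1019--1056.

\bibitem{KTW}A.~Klippel, L.~Taggi, and W.~Wu. \emph{Dimer model and random
lattice permutations with general weights,} arXiv:2609.29671.

\bibitem{LSM}E.~Lieb, T.~Schultz, and D.~Mattis. \emph{Two soluble models of an
antiferromagnetic chain,} Ann. Physics Vol. 16 (1961), pp. 407--466.

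\bibitem{NK}D.~R.~Nelson and J.~M.~Kosterlitz. \emph{Universal jump in the
superfluid density of two-dimensional superfluids,} Phys. Rev. Lett. Vol. 39
(1977), pp. 1201--1205.

\bibitem{Oss}R.~Osserman. \emph{On the inequality $\Delta u\ge f(u)$,} Pacific
J. Math. Vol. 7 (1957), pp. 1641--1647.

\bibitem{PR}M.~Passare and H.~Rullg\aa rd. \emph{Amoebas, Monge--Amp\`ere
measures, and triangulations of the Newton polytope,} Duke Math. J. Vol. 121
(2004), pp. 481--507.

\bibitem{Sim}B.~Simon. \emph{Correlation inequalities and the decay of
correlations in ferromagnets,} Comm. Math. Phys. Vol. 77 (1980), pp. 111--126.

\bibitem{SL}F.~H.~Stillinger and R.~Lovett. \emph{General restriction on the
distribution of ions in electrolytes,} J. Chem. Phys. Vol. 49 (1968), pp.
1991--1994.

\bibitem{Tag}L.~Taggi. \emph{Uniformly positive correlations in the dimer model
and macroscopic interacting self-avoiding walk in $\Z^d$, $d\ge3$,} Comm. Pure
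Appl. Math. Vol. 75 (2022), pp. 1183--1236.

\bibitem{TW}L.~Taggi and W.~Wu. \emph{Mermin--Wagner theorem for dimers, monomer
double-dimers, and spatial random permutations,} arXiv:2312.16911.

\end{thebibliography}
\end{document}
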